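\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mtheorem}{Main Theorem}
\newtheorem*{corollaryA}{Corollary A}
\newtheorem*{corollaryB}{Corollary B}
\newtheorem*{corollaryC}{Corollary C}
\newtheorem*{corollaryD}{Corollary D}
\newtheorem{case}[theorem]{Case}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\AN}{\dim_{\mathrm{AN}}}
\DeclareMathOperator{\asdim}{asdim}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}

\title{Assouad--Nagata dimension of systolic and quadric complexes}
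\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an $n$-dimensional systolic complex has Assouad--Nagata dimension at most $n$. Local finiteness is not required, and the bound is attained for every $n$. In particular, all uniformly locally finite systolic complexes have Yu's Property~A, and all systolic groups have finite asymptotic dimension and are exact. The proof also applies to quadric complexes. It follows that finitely presented graphical $C(6)$ groups and classical $C(4)$--$T(4)$ groups have finite Assouad--Nagata dimension. For finitely presented graphical $C(3)$--$T(6)$ groups we obtain the optimal bound~$2$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Much of the large-scale geometry of a space is reflected in how efficiently it can be cut into bounded pieces. Gromov's \emph{asymptotic dimension} \cite{Gr} counts how many pieces must come close to each other at a given scale. The \emph{Assouad--Nagata dimension} $\AN$ does the same, but requires the size of the pieces to be linear in the scale \cite{LaSch}. For a uniformly locally finite graph $G$ one has
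\[
\AN G<\infty\ \Longrightarrow\ \asdim G<\infty\ \Longrightarrow\ G\text{ has Property A}.
\]
Property A, in turn, yields a coarse embedding into a Hilbert space and the coarse Baum--Connes conjecture \cite{HiRo,Yu}. For finitely generated groups it is equivalent to exactness and to boundary amenability \cite{HiRo,Oz}.

This article concerns \emph{systolic} complexes, the flag completions of \emph{bridged} graphs \cite{SoCh,FaJa,Ch,JaSw,Hag}. They are a simplicial model of nonpositive curvature. Groups acting on them geometrically, the \emph{systolic groups}, have been conjectured to have finite asymptotic dimension; see \cite[Remark 4.12]{EnMa}. Blufstein, Chepoi, Gui and Osajda \cite{Fit} established Property~A for uniformly locally finite systolic complexes that are \emph{fit}, meaning that the levels of intervals are uniformly quasi-isometric to segments. They asked whether fitness can be dropped \cite[Question 10.1]{Fit}. We show that it can, and we strengthen the conclusion to a sharp dimension bound. Throughout, a complex is identified metrically with the vertex set of its $1$-skeleton.

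\begin{mtheorem}
Let $X$ be a systolic complex and let $n\ge1$. If $\dim X\le n$, then $\AN X\le n$. More generally, $\AN X\le n$ whenever $X$ has a vertex $o$ such that every vertex has at most $n$ neighbours closer to $o$.

For every $n$ there is an $n$-dimensional systolic complex with a geometric group action for which $\asdim X=\AN X=n$.
\end{mtheorem}

We deduce the upper bound from a statement about rooted graphs, Theorem~\ref{t:general}, which also covers quadric complexes. The main consequences are as follows.

\subsubsection*{Systolic groups}
The first corollary answers \cite[Question 10.1]{Fit} and confirms the conjecture mentioned above.

\begin{corollaryA}
Uniformly locally finite systolic complexes have Property A. A finitely generated group acting properly on such a complex has finite asymptotic dimension and is exact. Systolic groups, among them all almost-large-type Artin groups, have finite Assouad--Nagata dimension.
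\end{corollaryA}

\subsubsection*{Almost flat intervals}
A systolic complex has \emph{almost flat intervals} if all levels of its intervals are paths. In \cite{Flat} the Assouad--Nagata dimension of such complexes is bounded by $676$. The same bound is deduced there for simply connected graphical $C(3)$--$T(6)$ complexes that are \emph{tame}, that is, quasi-isometric to their systolic thickening. The authors conjecture that the correct bound for these small cancellation complexes is $2$. We prove this.

\begin{corollaryB}
Systolic complexes with almost flat intervals have Assouad--Nagata dimension at most $2$. The same holds for tame simply connected graphical $C(3)$--$T(6)$ complexes and for groups with finite graphical $C(3)$--$T(6)$ presentations.
\end{corollaryB}

\subsubsection*{Quadric complexes and small cancellation}
Quadric complexes \cite{Hoda} are the square counterparts of systolic complexes. Their $1$-skeleta are the hereditary modular graphs \cite{Ban}.

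\begin{corollaryC}
Let $n\ge1$. A quadric complex whose $1$-skeleton has no subgraph $K_{2,n+1}$ has Assouad--Nagata dimension at most $n$. In particular, uniformly locally finite quadric complexes have Property A.
\end{corollaryC}

The last corollary answers \cite[Question 10.3]{Fit} for graphical $C(6)$ complexes and for classical $C(4)$--$T(4)$ complexes. As in \cite{Fit}, such a complex is called uniformly locally finite if it becomes so when its cells are replaced by simplicial cones.

\begin{corollaryD}
Uniformly locally finite simply connected graphical $C(6)$ complexes and classical $C(4)$--$T(4)$ complexes have finite Assouad--Nagata dimension and Property A. The same holds for groups with finite presentations of either kind.
\end{corollaryD}

\subsection{Related results}
The closest earlier results are those of \cite{Fit} and \cite{Flat}. They rest on criteria of \v{S}pakula and Wright \cite{SpWr} and of Arzhantseva, Niblo, Wright and Zhang \cite{ANWZ}, respectively. Both criteria bound the cardinality of certain sets attached to the points of the space, and both papers restrict the size of intervals. In a general systolic complex the levels of an interval can grow exponentially \cite[Section 10]{Fit}. Our argument does not count the vertices of a level.

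We do use two ingredients of \cite{Fit}. One is the structure of levels \cite[Proposition 3.5]{Fit}, which goes back to Osajda and Przytycki \cite{OsPr}. The other is the idea of pushing a neighbourhood into one interval along normal clique paths \cite[Proposition 4.2]{Fit}. These paths were introduced by Januszkiewicz and \'Swi\k{a}tkowski \cite{JaSw}; see also \cite{ChChGi}. Our final step, from spheres to the whole graph, is a special case of the Hurewicz theorem of Brodskiy, Dydak, Levin and Mitra \cite{BDLM}; compare \cite{BBE}.

For finite-dimensional CAT(0) cube complexes, Wright \cite{Wr} showed that the asymptotic dimension is at most the dimension. The Main Theorem is a systolic analogue with linear control.

\subsection{Organization}
Section~\ref{s:prelim} collects known facts. In Section~\ref{s:cones} we introduce conically bridged graphs and state Theorem~\ref{t:general}.

To partition a sphere around $o$ at scale $r$, we project it towards $o$ along normal clique paths, over a distance proportional to $r$. Where the projection locally takes fewer than $n$ values, its fibres serve as the pieces. Elsewhere, nearby points have intervals to $o$ that agree near the projected points (Section~\ref{s:normal}). In Section~\ref{s:ribbons} we construct a single function $\alpha$, Lipschitz along spheres, that varies at a definite rate along levels of intervals. Cutting according to $\alpha$ produces the remaining pieces. The two kinds of pieces are combined in Section~\ref{s:proof}, where the Main Theorem and Corollaries A and B are proved.

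Section~\ref{s:quadric} treats quadric complexes and proves Corollaries C and D. Section~\ref{s:final} lists some open questions.

\section{Preliminaries}\label{s:prelim}

\subsection{Graphs}
Graphs are simplicial and, unless stated otherwise, connected. We write $u\sim v$ for adjacency, $d$ for the path metric, and $I(u,v)$ for the set of vertices on geodesics from $u$ to $v$. A \emph{level} of $I(u,v)$ consists of its vertices at a fixed distance from $u$. A set is \emph{convex} if it contains $I(u,v)$ whenever it contains $u$ and $v$. Sets of vertices are identified with the subgraphs they induce. A \emph{$3$-fan} is a path with three edges together with a vertex adjacent to all four of its vertices.

A graph is \emph{bridged} if it has no isometric cycle of length greater than $3$. A flag complex is \emph{systolic} if its $1$-skeleton is bridged. We use the following known facts.

\begin{enumerate}[(F1)]
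\item A graph is bridged if and only if its flag completion is simply connected and it has no induced $4$-cycles or $5$-cycles \cite{Ch,JaSw}.
\item Balls in a bridged graph are convex \cite{SoCh,FaJa}. Hence, for all $u,w$, the neighbours of $u$ that are closer to $w$ form a clique. As in \cite{Fit}, we refer to this property as (INC).
\item In a bridged graph, if all vertices of a finite nonempty clique are at distance $k\ge1$ from $w$, then they have a common neighbour at distance $k-1$ from $w$ \cite{JaSw}, \cite[Lemma 3.4]{Fit}.
\item Levels of intervals in a bridged graph are convex and contain no induced $3$-fan \cite[Proposition 3.5]{Fit}.
\end{enumerate}

\subsection{Assouad--Nagata dimension}
The \emph{mesh} of a partition of a metric space is the supremum of the diameters of its parts. Its \emph{$r$-multiplicity} is at most $n$ if every set of diameter at most $r$ meets at most $n$ parts.

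\begin{definition}
A graph $G$ satisfies $\AN G\le n$ if there is $C>0$ such that, for every integer $r\ge1$, its vertex set has a partition of mesh at most $Cr$ and $r$-multiplicity at most $n+1$. If the mesh is only required to be finite, we write $\asdim G\le n$.
\end{definition}

Both dimensions are quasi-isometry invariants of graphs, and $\asdim$ is monotone under coarse embeddings. The only fact about Property A that we need is that uniformly locally finite graphs of finite asymptotic dimension have it \cite{HiRo}.

\section{Conically bridged graphs}\label{s:cones}

\subsection{Cones}
Let $G$ be a graph with a base vertex $o$. Put $|v|=d(o,v)$ and $S_k=\{v:|v|=k\}$. A neighbour $u$ of $v$ is \emph{lower}, \emph{horizontal} or \emph{upper} according as $|u|-|v|$ equals $-1$, $0$ or $1$. A path is \emph{descending} if each of its vertices after the first is a lower neighbour of the previous one. The \emph{cone} of $z$ is $D(z)=I(z,o)$, the set of vertices reachable from $z$ by descending paths. Note that $D(u)\subseteq D(z)$ for $u\in D(z)$.

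\begin{definition}[Conically bridged]
The rooted graph $(G,o)$ is \emph{conically bridged} if
\begin{enumerate}[(B1)]
\item every cone induces a bridged graph, and
\item every finite nonempty clique contained in a sphere $S_k$, $k\ge1$, has a common lower neighbour.
\end{enumerate}
\end{definition}

\begin{theorem}\label{t:general}
Let $n\ge1$, and let $(G,o)$ be a conically bridged graph in which every vertex has at most $n$ lower neighbours. Then $\AN G\le n$.
\end{theorem}

\begin{lemma}\label{l:criterion}
Suppose that $(G,o)$ satisfies \textup{(B2)}, that the lower neighbours of each vertex form a clique, and that no cone contains an induced $4$-cycle or $5$-cycle. Then $(G,o)$ is conically bridged. In particular, a bridged graph is conically bridged for every choice of $o$.
\end{lemma}

\begin{proof}
By (F1), it suffices to contract closed walks in the flag completion of a cone. Let $S_k$, $k\ge1$, be the largest sphere met by such a walk. Push each of its edges lying in $S_k$ across a triangle to a common lower neighbour of its ends. Every remaining visit to $S_k$ then has the form $a,v,b$, where $a$ and $b$ are lower neighbours of $v$. These are equal or adjacent, so the visit can be removed. Induction on $k$ proves the first assertion. The second follows from (F1)--(F3).
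\end{proof}

From now until the end of the proof of Theorem~\ref{t:general}, we assume that $(G,o)$ and $n$ satisfy its hypotheses. Cones are then finite.

For a cone $D=D(z)$ we denote by $d_D$ its own path metric, so that $d\le d_D$. We have $d_D(o,u)=|u|$ and $d_D(z,u)=|z|-|u|$ for $u\in D$. Thus the bridged graph $D$ is itself an interval, with levels $D\cap S_k$. The facts (F1)--(F4) will be applied inside cones, with respect to $d_D$. In particular, (INC) and (F3) give the following.

\begin{enumerate}[(C1)]
\item The lower neighbours of a vertex form a clique.
\item The upper neighbours in $D$ of a vertex of $D$ form a clique.
\item The ends of a horizontal edge of $D$ have a common upper neighbour in $D$.
\end{enumerate}

\begin{lemma}\label{l:parent}
Let $u,w$ be vertices of a cone $D$ with $|u|\ge|w|$ and $w\notin D(u)$. Then $u$ has a horizontal neighbour $p\in D$ with $d_D(p,w)<d_D(u,w)$.
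\end{lemma}

\begin{proof}
Among the geodesics $(u=u_0,\dots,u_\ell=w)$ of $D$, choose one maximizing $\sum_i|u_i|$. Suppose that $u_i$ is a lower neighbour of $u_{i-1}$, with $i<\ell$. By (C2), $u_{i+1}$ is not an upper neighbour of $u_i$. If it were a horizontal neighbour, then by (C3) and (C2) we could replace $u_i$ by a common upper neighbour of $u_i$ and $u_{i+1}$, increasing the sum. Hence, once the geodesic descends, it descends all the way to $w$.

Since $w\notin D(u)$, the vertex $u_1$ is therefore not a lower neighbour of $u$. It is not an upper neighbour either, because the ball of radius $|u|$ around $o$ is convex in $D$. So we can take $p=u_1$.
\end{proof}

\subsection{Straight paths}
A walk $(u_0,\dots,u_\ell)$ contained in a sphere is a \emph{straight path} if $u_{i-1}$ and $u_{i+1}$ are distinct and nonadjacent for $0<i<\ell$. Every induced path in a sphere is straight. The next lemma is essentially Howorka's characterization of Ptolemaic graphs \cite{How}; we include a short proof.

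\begin{lemma}\label{l:geodesic}
A straight path contained in a cone $D$ is a geodesic of $D$.
\end{lemma}

\begin{proof}
We use induction on the length $\ell$, the case $\ell\le2$ being clear. Let $\ell\ge3$, and suppose that $d_D(u_0,u_\ell)<\ell$. The path $(u_0,\dots,u_{\ell-1})$ is a geodesic. By (INC) at $u_{\ell-1}$, the distance $d_D(u_0,u_\ell)$ is not $\ell-2$, so it equals $\ell-1$.

By (F3), some $t\in D$ adjacent to $u_{\ell-1}$ and $u_\ell$ satisfies $d_D(u_0,t)=\ell-2$. By convexity, $t$ lies in the same level as the path. We have $t\ne u_{\ell-2}$ because $t\sim u_\ell$, so $t\sim u_{\ell-2}$ by (INC). The walk $(u_0,\dots,u_{\ell-2},t)$ has length $\ell-1$ and is not a geodesic. By induction it is not straight, whence $t\sim u_{\ell-3}$. Also $u_{\ell-3}\nsim u_\ell$, as their distances to $u_0$ differ by $2$. Thus $t$ and $u_{\ell-3},\dots,u_\ell$ induce a $3$-fan, contrary to (F4).
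\end{proof}

\begin{lemma}\label{l:derive}
Let $(u_0,\dots,u_\ell)$, $\ell\ge2$, be a straight path in a cone. For $1\le i\le\ell$, let $y_i$ be any common lower neighbour of $u_{i-1}$ and $u_i$. Then $(y_1,\dots,y_\ell)$ is straight. It remains straight if we prepend a lower neighbour $y_0$ of $u_0$ with $y_0\nsim u_1$, or append a lower neighbour $y_{\ell+1}$ of $u_\ell$ with $y_{\ell+1}\nsim u_{\ell-1}$, or do both.
\end{lemma}

\begin{proof}
By (C2) and the assumptions on $y_0$ and $y_{\ell+1}$, we have $y_i\nsim u_{i+1}$ and $y_{i+1}\nsim u_{i-1}$ whenever these vertices are defined. Hence $y_i\ne y_{i+1}$, and so $y_i\sim y_{i+1}$ by (C1). Likewise $y_i\ne y_{i+2}$. If $y_i\sim y_{i+2}$, then $y_i,u_i,u_{i+1},y_{i+2}$ is an induced $4$-cycle in the cone, which is impossible.
\end{proof}

We call $(y_1,\dots,y_\ell)$ a \emph{derived path} of $(u_0,\dots,u_\ell)$.

\section{Normal clique paths and stability of cones}\label{s:normal}

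Let $Y_m$ be the graph whose vertices are the finite nonempty cliques contained in $S_m$. Two distinct cliques are adjacent in $Y_m$ when they are \emph{comparable}, that is, when one contains the other. This graph may be disconnected. We denote its path metric, with values in $[0,\infty]$, by $\varrho$, and its balls by $\cB_t(\sigma)$.

For $\sigma\in Y_m$ with $m\ge1$, let $\pi\sigma$ be the set of common lower neighbours of $\sigma$. By (B2) and (C1), it is a nonempty clique, and it has at most $n$ vertices. The sequence $\sigma,\pi\sigma,\pi^2\sigma,\dots$ is the \emph{normal clique path} of $\sigma$. If $\sigma\subseteq\tau$, then $\pi\tau\subseteq\pi\sigma$. In particular, $\pi\colon Y_m\to Y_{m-1}$ does not increase distances.

The following lemma is a version of \cite[Proposition 4.2]{Fit}.

\begin{lemma}\label{l:enter}
Let $\sigma,\tau\in Y_m$ with $\varrho(\sigma,\tau)\le t$. If $\sigma$ meets a cone $D$, then $\pi^j\tau\subseteq D$ for $t+1\le j\le m$.
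\end{lemma}

\begin{proof}
If a clique meets $D$, then its image under $\pi$ is contained in $D$. This settles the case $t=0$. For $t>0$, choose $\tau'$ comparable with $\tau$ such that $\varrho(\sigma,\tau')\le t-1$. By induction, $\pi^t\tau'\subseteq D$. The clique $\pi^t\tau$ is comparable with $\pi^t\tau'$, so it meets $D$, and the assertion follows.
\end{proof}

The next proposition says that where the normal clique paths do not merge, the cones of neighbouring vertices agree near these paths.

\begin{proposition}\label{p:stable}
Let $t,M\ge1$ and $R$ be integers with $60(M+t)\le R\le m$. Let $\sigma,\sigma'\in Y_m$ be comparable, and let $x\in\sigma$ and $y\in\sigma'$. Suppose that $\pi^R$ takes at least $n$ values on $\cB_t(\sigma)$. If $w\in D(x)\cap S_{m-R}$ is at $d_{D(x)}$-distance at most $M$ from a vertex of $\pi^R\sigma$, then $w\in D(y)$.
\end{proposition}

\begin{proof}
Suppose that $w\notin D(y)$. Write $D=D(x)$ and $\cB=\cB_t(\sigma)$. In this proof, ``closer to $w$'' refers to $d_D$. For $u\in D$ with $|u|\ge|w|$, define the \emph{excess}
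\[
e(u)=d_D(u,w)-(|u|-|w|)\ge0.
\]
It vanishes exactly when $w\in D(u)$. If $u'$ is a lower neighbour of $u$, then $e(u')\ge e(u)$, with equality exactly when $u'$ is closer to $w$ than $u$. Consequently, for every clique $\omega\subseteq D$ lying in a sphere $S_k$ with $k>|w|$,
\begin{equation}\label{e:mono}
\max_{\omega}e\le\min_{\pi\omega}e.
\end{equation}

Let $\tau\in\cB$ and $t+2\le j\le R$. By Lemma~\ref{l:enter}, $\pi^j\tau\subseteq D\cap D(y)$, so $e\ge1$ on $\pi^j\tau$. Projecting a shortest path of $Y_m$ from $\sigma$ to $\tau$ shows that
\[
e\le E:=M+t+1\quad\text{on }\pi^R\tau.
\]
Call an index $j$ with $t+2\le j<R$ \emph{steady for $\tau$} if $e$ is constant on $\pi^j\tau\cup\pi^{j+1}\tau$. By \eqref{e:mono}, the sum of the minimum and the maximum of $e$ on $\pi^j\tau$ is nondecreasing in $j$, and it increases at each index that is not steady. Therefore
\begin{equation}\label{e:steady}
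\text{for each $\tau\in\cB$, at most $2E$ indices are not steady for $\tau$.}
\end{equation}
Put $J=R-4E-2$. Since $R\ge16M+29t+26$, we have $J-(t+2)\ge6(2E+2t+1)$.

\begin{case}
The cliques in $\pi^J(\cB)$ are pairwise comparable.
\end{case}

For $J\le j\le R$, the family $\pi^j(\cB)$ is then a chain. It has at least $n$ members, each with at most $n$ vertices. So it has exactly $n$ members, of sizes $1,\dots,n$, and $\pi$ maps each of these chains to the next by an order-reversing bijection. Choose $\tau\in\cB$ such that $\pi^J\tau$ is a single vertex. For each of the $2E+1$ indices $j=J,J+2,\dots,R-2$, the clique $\pi^j\tau$ is a single vertex and $\pi^{j+1}\tau$ has $n$ vertices. By \eqref{e:steady}, one of these indices is steady. We obtain a vertex $v\in D$ with $n$ lower neighbours, all of the same positive excess as $v$.

Let $u$ be one of them. By Lemma~\ref{l:parent}, $u$ has a horizontal neighbour $q\in D$ closer to $w$. By (C3), $u$ and $q$ have a common upper neighbour $p\in D$. Then
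\[
d_D(p,w)\le d_D(q,w)+1=d_D(u,w)=d_D(v,w)-1.
\]
So $p\ne v$, and $p\sim v$ by (C2). By (INC) at $v$, the vertex $p$ is adjacent to all $n$ lower neighbours of $v$. It is also adjacent to $q$, which is not among them because $e(q)<e(u)$. Thus $p$ has $n+1$ lower neighbours, a contradiction.

\begin{case}
There are $\tau,\tau'\in\cB$ such that $\pi^J\tau$ and $\pi^J\tau'$ are incomparable.
\end{case}

Then $\pi^j\tau$ and $\pi^j\tau'$ are incomparable for all $j\le J$. For $t+2\le j\le J$, let $\beta_j$ be their distance in the subgraph of $Y_{m-j}$ spanned by the cliques contained in $D$. The sequence $\beta_j$ is nonincreasing, and $2\le\beta_j\le2t$. Hence at most $2E+2t$ indices $j\in[t+2,J)$ either are not steady for $\tau$ or satisfy $\beta_{j+1}<\beta_j$. So there are six consecutive indices $j_0,\dots,j_0+5$ in this range, all steady for $\tau$, with $\beta_{j_0}=\beta_{j_0+6}$.

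Let $\omega^0=\pi^{j_0}\tau$, $\omega^1$, $\omega^2$ be the first three cliques of a path realizing $\beta_{j_0}$, and put $\omega^i_s=\pi^s\omega^i$. For $0\le s\le6$, the image of this path under $\pi^s$ realizes $\beta_{j_0+s}$. Therefore $\omega^0_s$ and $\omega^2_s$ are incomparable, while both are comparable with $\omega^1_s$.

The excess has one value $\varepsilon\ge1$ on all of $\omega^0_0,\dots,\omega^0_6$. Each $\omega^1_s$ meets $\omega^0_s$, so \eqref{e:mono} forces $e\equiv\varepsilon$ on $\omega^1_1,\dots,\omega^1_5$. In the same way, $e\equiv\varepsilon$ on $\omega^2_2,\omega^2_3,\omega^2_4$. The cliques $\omega^0_s$ and $\omega^2_s$ either both contain $\omega^1_s$ or are both contained in it, and $\pi$ exchanges these two possibilities. Hence we can choose $s\in\{2,3\}$ with $\omega^0_s\cup\omega^2_s\subseteq\omega^1_s$.

Pick $a\in\omega^0_{s+1}\setminus\omega^2_{s+1}$, $b\in\omega^2_{s+1}\setminus\omega^0_{s+1}$ and $c\in\omega^1_{s+1}$. There are $u\in\omega^0_s$ with $u\nsim b$ and $v\in\omega^2_s$ with $v\nsim a$. We have $u\sim a,c$ and $v\sim b,c$, and hence $u\ne v$ and $u\sim v$. All five vertices have excess $\varepsilon$.

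By Lemma~\ref{l:parent}, $u$ has a horizontal neighbour $p\in D$ closer to $w$. By (INC) at $u$, we get $p\sim a,c$. Now $p$ and $v$ are distinct upper neighbours of $c$ in $D$, so $p\sim v$ by (C2). By (INC) at $v$, we get $p\sim b$. Then $a\sim b$ by (C1), and $a,u,v,b$ is an induced $4$-cycle in $D$. This contradiction completes the proof.
\end{proof}

\section{Ribbons and a transversal function}\label{s:ribbons}

We now construct the function $\alpha$. It will measure the distance to $o$ when travel along a flat strip perpendicular to the spheres costs one unit, however long the strip is. The model to keep in mind is a sector of the triangulated plane with apex $o$ and coordinates $(a,b)$, where $\alpha$ is roughly $|a-b|$.

\begin{definition}[Ribbon]
Let $k_0>k_1$ be even. A \emph{ribbon} is a family of vertices $c_{i,k}\in S_k$, indexed by $k_1\le k\le k_0$ and by the integers $i\equiv k\pmod 2$ with $|i|\le6$, such that
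\begin{enumerate}
\item each \emph{row} $(c_{i,k})_i$ is a straight path;
\item $c_{i,k}\sim c_{i',k-1}$ whenever both are defined and $|i-i'|=1$;
\item $c_{0,k-2}\in\pi^2\{c_{0,k}\}$ for all even $k$ with $k_1<k\le k_0$.
\end{enumerate}
For even $k$, the row has length $6$ and we call $c_{0,k}$ its \emph{centre}. The \emph{axis} of the ribbon is the descending path through $c_{0,k}$ for even $k$ and $c_{1,k}$ for odd $k$.
\end{definition}

The rows between any two even levels of a ribbon again form a ribbon. By (2), all rows with $k\le k_0-6$ are contained in the cone $D(c_{0,k_0})$.

A \emph{move} is either a \emph{step}, from a vertex to one of its lower neighbours, or a \emph{drop}, from the top centre $c_{0,k_0}$ of a ribbon to its bottom centre $c_{0,k_1}$. Let $\alpha(v)$ be the least number of moves leading from $v$ to $o$. The function $\alpha$ is defined on all of $G$ and involves no choice of a cone.

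\begin{lemma}\label{l:lip}
If $u$ and $v$ are horizontal neighbours, then $|\alpha(u)-\alpha(v)|\le2$.
\end{lemma}

\begin{proof}
We show that $\alpha(u)\le\alpha(v)+2$ by induction on $|v|$. Let $u_1$ be a common lower neighbour of $u$ and $v$. Let $v\to v'$ be the first move of an optimal sequence, so that $\alpha(v)=\alpha(v')+1$.

If this move is a step, then $u_1$ and $v'$ are equal or adjacent by (C1). Hence $\alpha(u)\le1+\alpha(u_1)\le3+\alpha(v')$.

If it is a drop, then the centre $c_{0,|v|-2}$ of its ribbon is adjacent to $u_1$, by condition (3). So two steps lead from $u$ to this centre, and at most one drop leads from there to $v'$. Again $\alpha(u)\le3+\alpha(v')$.
\end{proof}

Next we show that two ribbons in one cone cannot drift towards each other.

\begin{lemma}\label{l:parallel}
Let $k$ be even. Let $A_k,A_{k-1},A_{k-2}$ and $B_k,B_{k-1},B_{k-2}$ be consecutive rows of two ribbons, all contained in a cone $D$, with $d_D(A_k,B_k)\ge3$. Denote by $\Delta_j$ the largest $d_D$-distance between an end of $A_j$ and an end of $B_j$. Then $\Delta_{k-2}\ge\Delta_k$.
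\end{lemma}

\begin{proof}
Take a shortest path in $D$ from $A_k$ to $B_k$. By (F4), it lies in $S_k$. Let $(t,\dots,t')$ be its interior. In this interior, only $t$ has neighbours in $A_k$, and only $t'$ has neighbours in $B_k$.

By Lemma~\ref{l:geodesic}, $A_k$ is a geodesic, so the first and the last neighbour of $t$ on $A_k$ are at most two edges apart. Call the part of $A_k$ up to the first neighbour, and the part from the last neighbour onwards, the two \emph{tails} of $A_k$. Their lengths sum to at least $4$. Define the tails of $B_k$ in the same way, using $t'$.

A tail of $A_k$, the path $(t,\dots,t')$ and a tail of $B_k$ together form an induced path, which is a geodesic by Lemma~\ref{l:geodesic}. Choosing a longer tail on each side, we obtain a straight path $\Gamma$ of length $\Delta_k$ that begins with two edges of $A_k$ and ends with two edges of $B_k$. Reversing the indexing of the first ribbon if necessary, we may assume that $\Gamma$ begins with $c_{6,k},c_{4,k},c_{2,k}$.

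Choose a derived path $\Gamma'$ of $\Gamma$ that begins with $c_{5,k-1},c_{3,k-1}$ and ends with the corresponding edge of $B_{k-1}$. The vertex $c_{6,k-2}$ is a lower neighbour of $c_{5,k-1}$. It is not adjacent to $c_{3,k-1}$, since otherwise (C1) would make it equal or adjacent to $c_{2,k-2}$. The same argument applies at the other end of $\Gamma'$. By Lemma~\ref{l:derive}, a derived path of $\Gamma'$ therefore extends at both ends to a straight path of length $\Delta_k$. This path joins an end of $A_{k-2}$ to an end of $B_{k-2}$, and it is a geodesic by Lemma~\ref{l:geodesic}.
\end{proof}

\begin{proposition}\label{p:oscillation}
Let $D$ be a cone and let $m$ be even. Let $W\subseteq D\cap S_m$ induce a connected subgraph on which any two values of $\alpha$ differ by at most $s$. Then $W$ has $d_D$-diameter at most $30s+619$.
\end{proposition}

\begin{proof}
Any two vertices of $W$ are joined by an induced, hence straight, path in $W$. So it suffices to prove that $2\ell\le30s+618$ for every straight path $\gamma$ in $W$ of even length $2\ell\ge18$.

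Let $x,y$ be the ends of $\gamma$ and let $z$ be its midpoint. Choose optimal sequences of moves from $x$ and from $y$ to $o$. Replacing each drop by the axis of its ribbon gives descending paths $(x_k)$ and $(y_k)$, with $x_k,y_k\in D\cap S_k$.

\emph{Following $\gamma$ downwards.} We construct straight paths $\gamma_k$ from $x_k$ to $y_k$, for $k=m,m-1,\dots$. The path $\gamma_k$ is parametrized by the integers $i\equiv k\pmod2$ in an interval $[-p_k,q_k]$. We start with $\gamma_m=\gamma$ and $p_m=q_m=2\ell$.

Given $\gamma_k$, let $\gamma_{k-1}(i)$ be a common lower neighbour of $\gamma_k(i-1)$ and $\gamma_k(i+1)$, for $-p_k<i<q_k$. If $y_{k-1}\sim\gamma_k(q_k-2)$, we choose $\gamma_{k-1}(q_k-1)=y_{k-1}$. Otherwise we append $\gamma_{k-1}(q_k+1)=y_{k-1}$. We treat $x_{k-1}$ in the same way. By Lemma~\ref{l:derive}, $\gamma_{k-1}$ is straight, and
\[
p_{k-1}=p_k\pm1,\qquad q_{k-1}=q_k\pm1.
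\]
For even $k$ write $z_k=\gamma_k(0)$. We always choose $z_{k-2}$ in $\pi^2\{z_k\}$. This is allowed, because every vertex of that nonempty clique is adjacent to all lower neighbours of $z_k$.

We stop at the largest even $\kappa\le m$ with $\min\{p_\kappa,q_\kappa\}=18$. Such a $\kappa$ exists: at even levels $p_k$ and $q_k$ are even, they change by at most $2$ from one even level to the next, and $S_0$ is a single vertex. By symmetry, we may assume that $q_\kappa=18$. For even $k\in[\kappa,m]$, Lemma~\ref{l:geodesic} gives
\begin{equation}\label{e:far}
d_D(z_k,y_k)=q_k/2\ge9.
\end{equation}
If $\kappa<m$, then the vertices $\gamma_k(i)$ with $|i|\le6$ and $\kappa\le k\le m$ form a ribbon in $D$, which we call the \emph{central ribbon}.

\emph{Comparing $\alpha(z)$ with $\alpha(y)$.} Let $N$ be the number of moves in the optimal sequence of $y$ that end at a level at least $\kappa$. Then $\alpha(y_\kappa)\le\alpha(y)-N$. Indeed, if a drop is in progress at level $\kappa$, then its remainder is again a drop. Using the central ribbon and Lemma~\ref{l:lip}, we get
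\[
\alpha(z)\le1+\alpha(z_\kappa)\le19+\alpha(y_\kappa)\le19+\alpha(y)-N.
\]
Hence $N\le s+19$.

\emph{The effect of one move on $q_k$.} A step decreases $q_k$ by at most $1$. Consider a drop in the sequence of $y$, cut off at level $\kappa$ if it goes below that level. Over its first six levels, $q_k$ decreases by at most $6$. From then on, the rows of its ribbon lie in $D$. At each of the remaining even levels, \eqref{e:far} shows that its row is at $d_D$-distance at least $3$ from the row of the central ribbon. By Lemma~\ref{l:parallel}, the quantity $\Delta_k$ for these two ribbons does not decrease as we descend. Since $|\Delta_k-q_k/2|\le6$, the total decrease of $q_k$ over these levels is at most $24$. So a drop decreases $q_k$ by at most $30$.

The path $(y_m,\dots,y_\kappa)$ consists of $N$ moves and possibly a part of one more. Therefore $2\ell-18=q_m-q_\kappa\le30(N+1)\le30s+600$, as required.
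\end{proof}

\section{The proof of the Main Theorem}\label{s:proof}

\subsection{Partitions of spheres}

\begin{proposition}\label{p:sphere}
Put $C_0=2\cdot10^5$. For all integers $m\ge0$ and $r\ge1$, the space $(Y_m,\varrho)$ has a partition of $r$-multiplicity at most $n$ such that the union of the cliques in each part has diameter at most $C_0r$ in $G$.
\end{proposition}

\begin{proof}
Let $M=800r$, and choose $R\in\{50000r,\,50000r+1\}$ with $m-R$ even. If $m<R$, the trivial partition works. If $m\ge R$ and $n=1$, then comparable cliques have the same image under $\pi$, and the fibres of $\pi$ work. So assume that $m\ge R$ and $n\ge2$.

Fix a vertex in each clique of $Y_{m-R}$. For $\sigma\in Y_m$, let $v_\sigma$ be the vertex fixed in $\pi^R\sigma$. Every vertex of $\sigma$ is at distance $R$ from $v_\sigma$. If $\sigma$ and $\sigma'$ are comparable, then $v_\sigma$ and $v_{\sigma'}$ are equal or adjacent. By Lemma~\ref{l:lip},
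\begin{equation}\label{e:lip}
|\alpha(v_\sigma)-\alpha(v_{\sigma'})|\le2\varrho(\sigma,\sigma')\quad\text{for all }\sigma,\sigma'\in Y_m.
\end{equation}
Define
\[
a(\sigma)=\Big\lfloor\frac{\alpha(v_\sigma)}{2r}\Big\rfloor,\qquad
\delta(\sigma)=\inf\big\{t\ge0:\pi^R\text{ takes at least $n$ values on }\cB_t(\sigma)\big\},
\]
with $\inf\varnothing=\infty$. The number $a(\sigma)$ depends only on $\pi^R\sigma$, and $\delta(\sigma')\le\delta(\sigma)+\varrho(\sigma,\sigma')$.

Call $\sigma$ \emph{coarse} if either $a(\sigma)$ is even and $\delta(\sigma)\le r$, or $a(\sigma)$ is odd and $\delta(\sigma)\le2r$. Otherwise call $\sigma$ \emph{fine}. We partition the fine and the coarse cliques separately.
\begin{itemize}
\item Two fine cliques lie in the same part if they have the same image under $\pi^R$.
\item Two coarse cliques lie in the same part if they are joined by a sequence of coarse cliques with constant value of $a$, in which consecutive terms are at $\varrho$-distance at most $r$.
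\end{itemize}

\emph{Multiplicity.} Let $U\subseteq Y_m$ have diameter at most $r$. Split it into $U_0$ and $U_1$, where $a$ is even on $U_0$ and odd on $U_1$. By \eqref{e:lip}, $a$ is constant on each $U_i$. Hence all coarse cliques of $U_i$ lie in one part. If $U$ contains no fine clique, it thus meets at most $2\le n$ parts.

Suppose that $U$ contains a fine clique $\sigma$. Then $\delta(\sigma)>r$ and $U\subseteq\cB_r(\sigma)$. Since $\pi^R(U_0)$ and $\pi^R(U_1)$ are disjoint,
\[
|\pi^R(U_0)|+|\pi^R(U_1)|=|\pi^R(U)|\le n-1.
\]
The set $U_i$ meets at most $|\pi^R(U_i)|$ parts unless it contains both fine and coarse cliques, in which case it meets at most one more. This exception cannot occur for both values of $i$. Indeed, a coarse clique of $U_0$ has $\delta\le r$, a fine clique of $U_1$ has $\delta>2r$, and $U$ has diameter at most $r$. So $U$ meets at most $n$ parts.

\emph{Diameter.} The union of a part consisting of fine cliques has diameter at most $2R$. For the other parts we use the following claim.

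\begin{claim}\label{c:onecone}
Let $\sigma_0,\dots,\sigma_N$ be a walk in $Y_m$ on which $\delta\le3r$, and put $v_i=v_{\sigma_i}$. Suppose that any two of the numbers $\alpha(v_i)$ differ by at most $6r$. Then, for every $x_0\in\sigma_0$, the set $\{v_0,\dots,v_N\}$ is contained in $D(x_0)$ and has $d_{D(x_0)}$-diameter at most $M$.
\end{claim}

\begin{proof}
The set is connected and lies in $S_{m-R}$. Since $30\cdot6r+619\le M$, the diameter bound follows from the inclusion by Proposition~\ref{p:oscillation}. We prove the inclusion by induction on $N$.

Clearly $v_0\in D(x_0)$. Let $N\ge1$, and pick $x_1\in\sigma_1$. By the induction hypothesis, applied to $\sigma_1,\dots,\sigma_N$, each of $v_1,\dots,v_N$ lies in $D(x_1)$ at $d_{D(x_1)}$-distance at most $M$ from $v_1\in\pi^R\sigma_1$. We have $\delta(\sigma_1)\le3r$ and $60(M+3r)\le R$. Hence Proposition~\ref{p:stable} applies with $t=3r$, $\sigma=\sigma_1$, $\sigma'=\sigma_0$, $x=x_1$ and $y=x_0$. It shows that $v_1,\dots,v_N\in D(x_0)$.
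\end{proof}

Let $\sigma$ and $\sigma'$ be coarse cliques in the same part. Take a sequence as in the definition of the parts, and join its consecutive terms by geodesics of $Y_m$. Every clique of the resulting walk is within distance $r$ of a term of the sequence. So $\delta\le3r$ on the walk, and by \eqref{e:lip} the values of $\alpha$ in question differ by at most $6r$. By Claim~\ref{c:onecone}, $d(v_\sigma,v_{\sigma'})\le M$. The union of the part therefore has diameter at most $2R+M\le C_0r$.
\end{proof}

\subsection{From spheres to the whole graph}
The next lemma holds for any rooted graph. It is a special case of the Hurewicz theorem of \cite{BDLM}, and we give a direct proof for completeness.

\begin{lemma}\label{l:bands}
Suppose that there is $C\ge1$ such that, for all integers $k\ge0$ and $r\ge1$, the band $\{x:k\le|x|\le k+r\}$ has a partition of mesh at most $Cr$ and $r$-multiplicity at most $n$, with respect to the metric of $G$. Then $\AN G\le n$.
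\end{lemma}

\begin{proof}
Fix $r$. Put $h=(n+1)r$ and $Z_i=\{x:ih\le|x|<(i+1)h\}$.

Let $i$ be odd. Take a partition $\cP$ of $Z_i$ of mesh at most $2Cnr$ and $2nr$-multiplicity at most $n$. For $x\in Z_i$ and $0\le j\le n$, let $\cP(x,j)$ be the set of parts at distance at most $jr$ from $x$. These sets increase with $j$ and have between $1$ and $n$ members. So there is a least $j\in\{1,\dots,n\}$ with $\cP(x,j-1)=\cP(x,j)$, which we call the \emph{colour} of $x$. Grouping together the vertices with the same colour $j$ and the same set $\cP(x,j)$ gives a partition $\cQ_i$ of $Z_i$, of mesh at most $\Lambda=2(C+1)nr$.

If $x$ and $y$ have colour $j$ and $d(x,y)\le r$, then $\cP(x,j)=\cP(x,j-1)\subseteq\cP(y,j)$, and symmetrically. Hence a set of diameter at most $r$ meets at most one part of $\cQ_i$ of each colour. Choose a vertex $x_Q$ in each $Q\in\cQ_i$.

For even $i\ge0$, take a partition $\cP_i$ of $Z_{i-1}\cup Z_i\cup Z_{i+1}$ of mesh at most $C\rho$ and $\rho$-multiplicity at most $n$, where $\rho=3h+2\Lambda$. We label each vertex $x\in Z_i$ as follows.
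\begin{itemize}
\item If $i$ is even, the label is the part of $\cP_i$ containing $x$.
\item If $i$ is odd and $x\in Q\in\cQ_i$ has colour $j$, the label is the part containing $x_Q$ in $\cP_{i-1}$ when $|x|<ih+jr$, and in $\cP_{i+1}$ otherwise.
\end{itemize}
The vertices with a given label form a set of diameter at most $C\rho+2\Lambda$, which is a fixed multiple of $r$.

Let $U$ have diameter at most $r$. If $U$ meets $Z_i$ for an even $i$, then all its labels belong to $\cP_i$. They all meet a set of diameter at most $r+2\Lambda\le\rho$, so there are at most $n$ of them. Otherwise $U$ lies in a single $Z_i$ with $i$ odd, and it meets at most $n$ parts of $\cQ_i$, of distinct colours. For at most one $j$ does $U$ contain both a vertex with $|x|<ih+jr$ and a vertex with $|x|\ge ih+jr$. Hence $U$ carries at most $n+1$ labels.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:general}]
We verify the hypothesis of Lemma~\ref{l:bands} with $C=2C_0+4$. If $k<r$, the band has diameter at most $4r$. Otherwise put $m=k-r$, and for $|x|\ge m$ let $\sigma_x=\pi^{|x|-m}\{x\}\in Y_m$.

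If $x\sim y$ and $|x|,|y|\ge m$, then $\varrho(\sigma_x,\sigma_y)\le2$. This follows from $\{x\}\subseteq\{x,y\}\supseteq\{y\}$ when $|x|=|y|$, and from $\{y\}\subseteq\pi\{x\}$ when $|y|<|x|$. A geodesic of length at most $r$ between two vertices of the band stays at levels at least $m$. So $x\mapsto\sigma_x$ maps subsets of the band of diameter at most $r$ to sets of diameter at most $2r$. Moreover, each $x$ in the band is within distance $2r$ of the vertices of $\sigma_x$. Pulling back the partition given by Proposition~\ref{p:sphere} at scale $2r$ yields the required partition of the band.
\end{proof}

\subsection{Systolic complexes}

\begin{proof}[Proof of the Main Theorem]
By Lemma~\ref{l:criterion}, the $1$-skeleton of $X$ is conically bridged for every base vertex. A vertex spans a simplex with its lower neighbours, so it has at most $\dim X$ of them. Both upper bounds now follow from Theorem~\ref{t:general}.

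For sharpness we use the construction of Januszkiewicz and \'Swi\k{a}tkowski \cite[Section 19]{JaSw}. For every $n$ it provides a compact orientable $n$-dimensional pseudomanifold $K$ whose universal cover $X$ is systolic. Finite-dimensional systolic complexes are contractible \cite{JaSw}, and $H_n(K)\ne0$, so $\pi_1(K)$ has cohomological dimension $n$. For a group with a finite classifying space, the cohomological dimension is at most the asymptotic dimension \cite{Gr,Dr}. Hence $n\le\asdim X\le\AN X\le n$.
\end{proof}

\begin{proof}[Proof of Corollary A]
A uniformly locally finite complex is finite-dimensional, so the Main Theorem and \cite{HiRo} give the first assertion. The orbit map of a proper action of a finitely generated group is a coarse embedding, and it is a quasi-isometry if the action is geometric. Almost-large-type Artin groups are systolic by \cite{HuOs}.
\end{proof}

\begin{proof}[Proof of Corollary B]
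The lower neighbours of a vertex $v$ form a clique in a level of $I(v,o)$. If this level is a path, there are at most two of them, and the Main Theorem applies with $n=2$. The thickening of a simply connected graphical $C(3)$--$T(6)$ complex is systolic and has almost flat intervals \cite[Propositions 7.3 and 7.4]{Fit}. A tame complex is quasi-isometric to its thickening, and the Cayley complex of a finite presentation is tame \cite{Flat}.
\end{proof}

The triangulated plane shows that the bound in Corollary B is optimal.

\section{Quadric complexes and small cancellation}\label{s:quadric}

Let $H$ be the $1$-skeleton of a quadric complex. It is a hereditary modular graph \cite{Ban,Hoda}. We need three properties of such graphs: $H$ is bipartite, it has no induced $6$-cycle, and it satisfies the \emph{quadrangle condition}. The last property says that if two distinct vertices at distance $k$ from a vertex $x$ have a common neighbour at distance $k+1$ from $x$, then they have one at distance $k-1$ from $x$.

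Fix a vertex $o$. Let $G$ be obtained from $H$ by joining every two distinct vertices that have a common upper neighbour. All new edges are horizontal, so $G$ and $H$ have the same spheres around $o$, the same lower neighbours and the same cones. Moreover, $d_G\le d_H\le2d_G$.

\begin{proposition}\label{p:quadric}
The rooted graph $(G,o)$ is conically bridged.
\end{proposition}

\begin{proof}
We apply Lemma~\ref{l:criterion}. The lower neighbours of a vertex form a clique by construction.

To prove (B2), we use induction on the size of the clique $K$. For $|K|=1$ the assertion is trivial, and for $|K|=2$ it is the quadrangle condition. Otherwise choose distinct $a,b,c\in K$, and let $x_a,x_b,x_c$ be common lower neighbours of $K\setminus\{a\}$, $K\setminus\{b\}$, $K\setminus\{c\}$, respectively. One of them is adjacent to all of $K$, since otherwise $a,x_b,c,x_a,b,x_c$ would be an induced $6$-cycle of $H$.

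Now let $D=D(z)$ be a cone. For two distinct vertices in one level of $D$, the following are equivalent: they are adjacent in $G$; they have a common lower neighbour; they have a common upper neighbour in $D$. This follows from the quadrangle condition with respect to $o$ and to $z$. Thus (C1)--(C3) hold in $D$, and the description of $D$ is symmetric under exchanging $o$ and $z$.

Suppose that $Z$ is an induced cycle of length $4$ or $5$ in $D$. By (C1) and (C2), no vertex of $Z$ has two lower neighbours or two upper neighbours in $Z$. It follows that either $Z$ lies in one level, or $Z$ consists of two horizontal paths in consecutive levels, each with at least two vertices, and two edges joining their ends.

First suppose that both horizontal paths are single edges. Adding a common upper neighbour of the upper edge and a common lower neighbour of the lower edge gives an induced $6$-cycle of $H$, which is impossible. These are the only $4$-cycles that occur in the proof of Lemma~\ref{l:derive}. Hence that lemma holds in $D$, and its proof applies equally to closed walks that are straight at every vertex.

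Next suppose that $Z$ lies in one level. Taking derived paths repeatedly, we get such a closed walk in every lower level of $D$. This is absurd, since $S_0$ is a single vertex.

Finally, suppose that $Z$ consists of a horizontal path with three vertices and a horizontal edge $ab$. By symmetry we may assume that $ab$ is the lower one. By Lemma~\ref{l:derive}, a derived path $(p,q)$ of the upper path extends to a straight path $(a,p,q,b)$. Since $a\sim b$, this is an induced $4$-cycle in one level, which we have just excluded.
\end{proof}

\begin{proof}[Proof of Corollary C]
Suppose that a vertex $v$ has $n+1\ge2$ lower neighbours. By (B2), they have a common lower neighbour, and together with it and $v$ they span a $K_{2,n+1}$ in $H$. So if $H$ has no such subgraph, then Proposition~\ref{p:quadric} and Theorem~\ref{t:general} give $\AN H=\AN G\le n$. If all degrees in $H$ are at most $n$, the hypothesis holds automatically.
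\end{proof}

\begin{proof}[Proof of Corollary D]
We may assume that every edge lies in a cell, by attaching a new hexagon along each edge that does not, as in \cite[Section 8]{Fit}. This preserves the hypotheses and the quasi-isometry type.

For a simply connected graphical $C(6)$ complex, the nerve of the cover by cells is systolic \cite{Wise,OsPry}. For a simply connected classical $C(4)$--$T(4)$ complex, the incidence graph of vertices and $2$-cells is the $1$-skeleton of a quadric complex \cite{Hoda}. If the original complex is uniformly locally finite, then in both cases the new complex is uniformly locally finite and quasi-isometric to it. Now apply the Main Theorem or Corollary C.

Groups with finite presentations of these two kinds act geometrically on systolic complexes \cite{OsPry} and on quadric complexes \cite{Hoda}, respectively.
\end{proof}

\section{Final remarks and further questions}\label{s:final}

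The Main Theorem is sharp in terms of the dimension of the complex. The bounds behind Corollary D, however, depend on the small cancellation complex, because the associated systolic or quadric complex may contain large cliques or bicliques. We do not know whether Corollary B extends to these classes.

\begin{question}
Do groups with finite $C(6)$ or $C(4)$--$T(4)$ presentations have Assouad--Nagata dimension at most $2$?
\end{question}

Theorem~\ref{t:general} requires only one base vertex, and, as Section~\ref{s:quadric} shows, the graph may be modified in a way that depends on this vertex. This suggests looking for further examples.

\begin{question}
Which groups are quasi-isometric to a conically bridged graph with boundedly many lower neighbours at each vertex? Does this class contain all weakly systolic groups?
\end{question}

\end{document}
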